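\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\bV}{{\bf V}}
\newcommand{\bW}{{\bf W}}
\newcommand{\bG}{{\bf G}}
\newcommand{\bc}{{\bf c}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbS}{{\mathbb S}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\con}{\operatorname{con}}
\newcommand{\no}{\operatorname{no}}
\newcommand{\rest}{{\restriction}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\vare}{\varepsilon}

\begin{document}

\title{Generating an ultrafilter on $\omega_1$ by few sets}
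\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that it is consistent, relative to ZFC alone, that a uniform ultrafilter on $\omega_1$ is generated by $\aleph_2$ sets while $2^{\aleph_1}=\aleph_3$. This answers a question of Kunen. The ultrafilter can be taken to be reasonable in the sense of Shelah. On an inaccessible cardinal $\lambda$, in contrast, every reasonable ultrafilter needs $2^\lambda$ generators.
\end{abstract}

\maketitle

\section{Introduction}

Kunen asked whether a uniform ultrafilter on $\omega_1$ can have a base of size less than $2^{\aleph_1}$ (see \cite{RaSh}). On $\omega$ ultrafilters with small bases are easy to force, and the usual examples are $P$--points. Shelah \cite{Sh830} proposed {\em reasonable ultrafilters\/} as a substitute for $P$--points on uncountable cardinals, and a small base is the first goal on his list. Ros{\l}anowski and Shelah pursued it in \cite{RS889,RS890}. In \cite{RS890} they obtained small {\em generating systems\/} at an inaccessible $\lambda$, but one member of such a system may stand for $2^\lambda$ sets. In \cite{RS889} they gave conditions, involving a Kurepa tree, under which $2^\lambda$ sets are indeed needed.

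\begin{definition}
Let $D$ be a uniform ultrafilter on a regular cardinal $\lambda>\omega$.
\begin{enumerate}
\item $\chi(D)$ is the least size of a base of $D$.
\item (\cite{Sh830}) $D$ is {\em weakly reasonable\/} if each $f:\lambda\to\lambda$ has a club $C$ with $\bigcup_{\delta\in C}[\delta,\delta+f(\delta))\notin D$.
\item (\cite{Sh830,RS889}) $D$ is {\em reasonable\/} if, in addition, it is a directed union of filters of the form $\{A: A\cap Z_\alpha\in d_\alpha\text{ for all large }\alpha<\lambda\}$. Here the $Z_\alpha$ are bounded sets, each lying above the earlier ones, and $d_\alpha$ is a non-principal ultrafilter on $Z_\alpha$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main}
Assume {\rm GCH}. In some cardinal preserving forcing extension, $2^{\aleph_0}=2^{\aleph_1}=\aleph_3$ and there is a reasonable (in particular, uniform) ultrafilter $D$ on $\omega_1$ with $\chi(D)=\aleph_2$.
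\end{theorem}

Uniform ultrafilters with $\chi(D)<2^\lambda$ were known to be possible when $\lambda$ is supercompact \cite{BFFM}, when $\lambda=\aleph_\omega$ \cite{GGS}, and when $\lambda$ is $2^{\aleph_0}$ or $\aleph_{\omega+1}$ \cite{RaSh}. All these results use large cardinals. At $\omega_1$ the closest work is that of Benhamou, Moore and Serafin \cite{BMS}, who showed that a uniform ultrafilter need not have the maximal Tukey type.

We add $\aleph_3$ reals by a forcing whose conditions are solution sets of systems of $\aleph_1$ Boolean equations. Up to finite changes, all these systems are copies of $\aleph_2$ systems, which increase modulo finite sets. Section 2 describes the structure along which they are copied. It is a simplified morass with linear limits (Velleman \cite{Ve}), with weights that behave like Todorcevic's function $\varrho$ \cite{To}. Section 3 contains the Ramsey theory that lets a system decide a subset of $\omega_1$. It rests on the Halpern--L\"auchli theorem \cite{HL}, and Proposition \ref{countable} is a relative of Laver's infinite-dimensional version \cite{La}. In Section 4 the systems are added by a ccc forcing. This part owes much to Koszmider's strong chains \cite{Ko} and to Jensen's method of sealing antichains \cite{Je}. Theorem \ref{main} is proved in Section 5. In Section 6 we show that it has no analogue when $\lambda=\lambda^{<\lambda}$.

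\medskip
\noindent{\bf Notation:}
\begin{enumerate}
\item $A\subseteq^* B$ means that $A\setminus B$ is {\em finite}, and $=^*$ is used accordingly.
\item In forcing, larger conditions are stronger. We do not distinguish typographically between an object and its name.
\item A {\em model\/} is a countable elementary submodel $N$ of a large $\mathcal H(\mu)$ containing the scaffold under discussion. We put $\delta_N=N\cap\omega_1$.
\end{enumerate}

\section{Scaffolds}

\begin{definition}\label{scaffold}
A {\em scaffold\/} of height $\eta^*<\omega_2$ consists of ordinals $\theta_\eta<\omega_2$ for the {\em ranks\/} $\eta\le\eta^*$, sets $\cF_{\zeta,\eta}$ of increasing maps $\theta_\zeta\to\theta_\eta$ for $\zeta\le\eta$, and some distinguished maps $e$, the {\em generators}, with {\em weights\/} $w(e)<\omega_1$.

A member of $\cF_{\zeta,\eta}$ is a map {\em from $\zeta$ into $\eta$}, and it is {\em proper\/} if $\zeta<\eta$. A map $f$ is {\em $\gamma$--short\/} if it is a composition of finitely many (possibly zero) generators of weight $\le\gamma$, and $|f|$ is the least such $\gamma$. The {\em level\/} $\ell(\nu)$ of $\nu<\theta_\eta$ is the least $\gamma\ge1$ such that $\nu=f(0)$ for a $\gamma$--short $f\in\cF_{0,\eta}$. We demand the following.
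\begin{enumerate}
\item[(a)] $\theta_0=1$, $\cF_{\eta,\eta}=\{{\rm id}\}$, and $\cF_{\xi,\eta}=\{f\circ g:f\in\cF_{\zeta,\eta},\ g\in\cF_{\xi,\zeta}\}$ for $\xi\le\zeta\le\eta$.
\item[(b)] If $\eta=\zeta+1$, then for some $\sigma\le\theta_\zeta$ the set $\cF_{\zeta,\eta}$ consists of the inclusion and of the map that fixes the ordinals below $\sigma$ and moves $[\sigma,\theta_\zeta)$ onto $[\theta_\zeta,\theta_\eta)$. These are the generators into $\eta$. If $\sigma<\theta_\zeta$, they have the same weight, which is at least $\ell(\sigma)$. If $\sigma=\theta_\zeta$, they coincide, the weight is $0$, and $\eta$ is called {\em idle}.
\item[(c)] If $\eta$ is a limit, then the generators into $\eta$ form a {\em thread\/} $\langle e_\alpha:\alpha<o(\eta)\rangle$, where $o(\eta)\le\omega_1$ is a limit ordinal and $e_\alpha\in\cF_{\eta_\alpha,\eta}$. Moreover:
\begin{itemize}
\item the $\eta_\alpha$ increase strictly and continuously to $\eta$, and the weights increase strictly and continuously from $w(e_0)=0$;
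\item for $\alpha<\beta$ we have $e_\alpha=e_\beta\circ e_{\alpha,\beta}$ with $e_{\alpha,\beta}\in\cF_{\eta_\alpha,\eta_\beta}$, and $|e_{\alpha,\alpha+1}|\le w(e_{\alpha+1})$;
\item the ranges of the $e_\alpha$ cover $\theta_\eta$, and each proper map into $\eta$ is $e_\alpha\circ f$ for some $\alpha$ and some map $f$;
\item for limit $\delta<o(\eta)$ the thread of $\eta_\delta$ is $\langle e_{\alpha,\delta}:\alpha<\delta\rangle$, and $w(e_{\alpha,\delta})=w(e_\alpha)$.
\end{itemize}
\end{enumerate}
\end{definition}

By induction on $\eta$, every map is a composition of generators, the ranges of the members of $\cF_{\zeta,\eta}$ cover $\theta_\eta$, and
\begin{enumerate}
\item[$(*)$] if $f,f'\in\cF_{\zeta,\eta}$ and $f(\nu)=f'(\nu')$, then $\nu=\nu'$ and $f\rest\nu=f'\rest\nu$.
\end{enumerate}
So each $\nu<\theta_\eta$ has a unique preimage $\nu\dn\zeta<\theta_\zeta$. Likewise, for $f\in\cF_{\xi,\eta}$ and $\xi\le\zeta\le\eta$ there is a unique $f\dn\zeta\in\cF_{\xi,\zeta}$ with $f=f'\circ(f\dn\zeta)$ for some $f'\in\cF_{\zeta,\eta}$. Let $\alpha^-$ be the largest non-successor ordinal $\le\alpha$. The last demand in (c) gives:
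\begin{enumerate}
\item[$(\dagger)$] if $f$ is a proper $\gamma$--short map into a limit rank and $\gamma<w(e_\alpha)$, then $f=e_\beta\circ f'$, where $f'$ is $\gamma$--short, $\alpha^-\le\beta\le\alpha$, and $\beta<\alpha$ unless $\alpha$ is a limit.
\end{enumerate}

\begin{lemma}\label{basic}
\begin{enumerate}
\item Only countably many maps into a given rank are $\gamma$--short. In a thread, $|e_{\alpha,\beta}|\le w(e_\beta)$.
\item If $\xi\le\zeta\le\eta$, and both $f\in\cF_{\xi,\eta}$ and some member of $\cF_{\zeta,\eta}$ are $\gamma$--short, then $f=f'\circ(f\dn\zeta)$ with both factors $\gamma$--short.
\item $\max(\ell(\nu),|f|)=\max(\ell(f(\nu)),|f|)$.
\item If $\delta<o(\eta)$ is a limit and $\gamma<w(e_\delta)$, then the proper $\gamma$--short maps into $\eta$ are the maps $e_\delta\circ f$ with $f$ proper and $\gamma$--short. Hence $e_\delta$ is a level preserving bijection between the ordinals of level $\le w(e_\delta)$ in $\theta_{\eta_\delta}$ and those in $\theta_\eta$.
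\item For $\zeta\le\eta$ there is a finite set $\mathcal G$ of maps into $\zeta$ with this property: if $\xi\le\zeta$ and $f\in\cF_{\xi,\eta}$, then $f\dn\zeta=g\circ f'$ with $g\in\mathcal G$ and $|f'|\le|f|$.
\item Call $\sigma\le\theta_\eta$ {\em $\gamma$--low\/} if $\sigma=\theta_\eta$ or $\ell(\sigma)\le\gamma$. If $\sigma$ is $\gamma$--low and $f,f'\in\cF_{\xi,\eta}$ are $\gamma$--short, then $f^{-1}[\sigma]$ and $\{\nu:f(\nu)=f'(\nu)\}$ are $\gamma$--low ordinals.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows by induction, as $w(e_\alpha)\ge\alpha$. By (1), two proper $\gamma$--short maps into $\eta$ can be written as $e\circ f_1$ and $e'\circ f_1'$, where $f_1,f_1'$ are $\gamma$--short and $e,e'$ are generators of weight $\le\gamma$ from the same rank. At a limit rank $e=e'$. This gives (2) by induction on $\eta$. In (3) one inequality is clear and the other is (2) with $\xi=0$. Part (4) follows from \ref{scaffold}(c) and (3).

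(5) Use induction on $\eta$. The cases of $\eta=\zeta$ and of a successor are immediate. For limit $\eta>\zeta$ let $\alpha$ be least with $\eta_\alpha\ge\zeta$. If $|f|\ge w(e_\alpha)$, then $|f\dn\eta_\alpha|\le|f|$ by (2), and we use the set given for $\eta_\alpha$. Otherwise write $f=e_\beta\circ f'$ as in $(\dagger)$. Then $\eta_\beta\le\zeta$, by continuity if $\beta=\alpha$, and we take $g=e_\beta\dn\zeta$. Only finitely many $\beta$ occur.

(6) Again use induction on $\eta$. For the first assertion it suffices to treat a generator. At a successor rank $\zeta+1$ the preimage of $\sigma$ is $\sigma\dn\zeta$, or $\theta_\zeta$, or the splitting point $\sigma_0$ from \ref{scaffold}(b). All of these are $\gamma$--low. For $e_\alpha$ and $\sigma<\theta_\eta$, write $\sigma=e_\beta(\sigma')$ with $\beta\ge\alpha$, $w(e_\beta)\le\gamma$ and $\ell(\sigma')\le\gamma$, and apply the inductive hypothesis to $e_{\alpha,\beta}$. For the second assertion factor $f,f'$ as above. They agree where $f_1,f_1'$ agree, except that for $e\ne e'$ we must intersect with $f_1^{-1}[\sigma_0]$.
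\end{proof}

The next notion says which coordinates may depend on which.

\begin{definition}
Let $\mu\le\nu<\theta_\eta$.
\begin{enumerate}
\item The pair $(\nu,\mu)$ is {\em legal\/} if $\ell(\mu)\le\ell(\nu)$ and $\mu\in\ran f$ for every map $f$ into $\eta$ with $\nu\in\ran f$ and $|f|<\ell(\nu)$.
\item For a map $g$ into $\eta$, the pair is {\em $g$--legal\/} if either $\nu\notin\ran g$ or the pair is the $g$--image of a legal pair. For a finite set $H$ of such maps, it is {\em $H$--legal\/} if it is legal and $g$--legal for all $g\in H$.
\item An {\em $H$--path\/} from $\nu$ to $\mu$ is a sequence $\nu=\nu_0>\dots>\nu_k=\mu$, $k\ge0$, in which consecutive pairs are $H$--legal.
\end{enumerate}
\end{definition}

Note that $(\nu,\nu)$ is always $H$--legal, and that the bijection in \ref{basic}(4) preserves legality in both directions.

\begin{lemma}\label{legal}
Let $f\in\cF_{\zeta,\eta}$.
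\begin{enumerate}
\item If $|f|<\ell(\nu)$, then $(\nu,\mu)$ is legal if and only if $(f(\nu),f(\mu))$ is. Hence a legal pair whose first term has level $>|g|$ is $g$--legal.
\item For each finite set $H$ of maps into $\eta$ there is a finite set $H'$ of maps into $\zeta$ such that $f$ takes $H'$--legal pairs to $H$--legal pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The conditions on levels are equivalent by \ref{basic}(3). Legality of the image implies legality of the pair, by composing maps with $f$. Conversely, let $(\nu,\mu)$ be legal, $g\in\cF_{\xi,\eta}$, $|g|<\ell(\nu)$ and $f(\nu)\in\ran g$. If $\xi\ge\zeta$, then $f(\mu)\in\ran g$ by $(*)$. If $\xi<\zeta$, then $|g\dn\zeta|<\ell(\nu)$ by \ref{basic}(2). So $\mu\in\ran(g\dn\zeta)$, and $(*)$ applies again.

(2) Use induction on $\eta$, assuming that $f$ is proper. Let $g\in H$ be a map from $\xi<\eta$. By $(*)$, the $f$--image of a pair is $g$--legal if $\xi\le\zeta$ and the pair is $(g\dn\zeta)$--legal. The same holds if $\xi>\zeta$ and the $(f\dn\xi)$--image of the pair is legal, which the inductive hypothesis lets us arrange. It remains to make the image legal, and by induction we may assume that $f$ is a generator.

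At a successor rank, images of legal pairs are legal. Indeed, either (1) applies, or both terms of the image have level $w(f)$, and no proper map $g$ into $\eta$ has $|g|<w(f)$.

For $f=e_\alpha$ take $H'=\{e_{\beta,\alpha}:\alpha^-\le\beta<\alpha\}$. Given an $H'$--legal pair $(\nu,\mu)$, let $\beta\ge\alpha^-$ be least with $f(\nu)\in\ran e_\beta$. The image pair is the $e_\beta$--image of a legal pair $(\nu',\mu')$. If $\ell(\nu')>w(e_\beta)$, use (1). Otherwise $\beta>0$. If $\beta$ is a limit, use \ref{basic}(4). If $\beta$ is a successor, then every proper $g$ with $f(\nu)\in\ran g$ has $|g|\ge w(e_\beta)$. So $\ell(f(\nu))=w(e_\beta)\ge\ell(f(\mu))$, and the image is legal.
\end{proof}

\begin{lemma}\label{path}
Let $\eta$ be a limit rank, $\mu\in\ran e_\alpha$, $\ell(\mu)\le w(e_\alpha)$, and $\mu<\nu\notin\ran e_\alpha$. Then there is an $\emptyset$--path from $\nu$ to $\mu$ that meets $\ran e_\alpha$ only at $\mu$.
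\end{lemma}

\begin{proof}
Use induction on $\ell(\nu)$, which exceeds $w(e_\alpha)$. Suppose that $(\nu,\mu)$ is not legal. Choose $f\in\cF_{\xi,\eta}$ with $\nu\in\ran f$, $|f|<\ell(\nu)$ and $\xi$ least. By $(*)$, the set $\ran f\cap(\nu+1)$ is included in the range of every other such map, from any rank. Hence $\mu\notin\ran f$. Put $\gamma=\max(|f|,w(e_\alpha))<\ell(\nu)$. It suffices to find $\nu'\in\ran f\setminus\ran e_\alpha$ with $\mu<\nu'\le\nu$ and $\ell(\nu')\le\gamma$, since then $(\nu,\nu')$ is legal.

The ordinal $\sigma_1=f^{-1}[\mu]$ is $\gamma$--low. If $\xi\ge\eta_\alpha$, write $e_\alpha=f'\circ g$ with $f'\in\cF_{\xi,\eta}$. As $\mu\in\ran f'\setminus\ran f$, we get $f(\sigma_1)\notin\ran f'$ from $(*)$, and $\nu'=f(\sigma_1)$ works. If $\xi<\eta_\alpha$, write $f=f'\circ g$ with $f'\in\cF_{\eta_\alpha,\eta}$ and both factors $\gamma$--short. Then $\sigma_2=f^{-1}[\ran e_\alpha]$ is the $g$--preimage of the set where $f'$ and $e_\alpha$ agree. So it is a $\gamma$--low ordinal, and $\nu'=f(\max(\sigma_1,\sigma_2))$ works.
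\end{proof}

\section{Systems of equations}

\begin{definition}
Fix a rank $\eta$.
\begin{enumerate}
\item The {\em cells\/} are the members of $V_\eta=\theta_\eta\times\omega$, ordered lexicographically, and the sets $\{\nu\}\times\omega$ are the {\em blocks}. Maps, levels, legality and paths apply to cells through their first coordinates.
\item An {\em equation\/} has the form $x(v)=\varphi(x(u_1),\dots,x(u_m))$, where $u_1<\dots<u_m<v$ are cells and $\varphi:2^m\to2$. Its {\em head\/} is $v$, its {\em arguments\/} are the $u_j$, and its level is $\ell(v)$. It is {\em constant\/} if $m=0$. It is legal ($H$--legal) if all the pairs $(v,u_j)$ are.
\item A {\em system\/} is a set $p$ of legal equations with distinct heads. It is a system {\em on $Z$} if its heads and arguments lie in $Z$. Cells that are not heads are {\em free}. For any set $p$ of equations, $[p]\subseteq2^{V_\eta}$ is its set of solutions.
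\item For finite $F\subseteq V_\eta$ and finite $H$, let $T(F,H)$ be the set of legal equations that have their head in $F$ or are not $H$--legal. Subsets of such sets are {\em small}. For small $T$, $\con(T)$ is the finite set of heads of constant equations in $T$. A system is {\em tame\/} if it has finite intersection with every small set.
\item A set $C$ of cells is a {\em stream\/} if for every $u\in C$ and every finite $H$, all but finitely many $v\in C$ lie above $u$ and have an $H$--path to $u$.
\item A sequence $\langle T_n:n<\omega\rangle$ of small sets is {\em streamed\/} if $\bigcup_n\con(T_n)$ is covered by finitely many streams and no cell lies in infinitely many $\con(T_n)$. It is {\em protected\/} if, moreover, no equation lies in infinitely many $T_n$.
\item For small $T$ and $\xi\le\eta$, let $T\dn\xi$ be the set of legal equations $\vare$ of rank $\xi$ such that $f(\vare)\in T$ for some $f\in\cF_{\xi,\eta}$ with $|f|<\ell(\vare)$. A sequence $\langle T_\xi:\xi<\eta\rangle$, with $T_\xi$ small of rank $\xi$, is {\em light\/} if for each limit $\rho\le\eta$ there is a small $T$ of rank $\rho$ with $T_\xi\subseteq T\dn\xi$ for all large $\xi<\rho$.
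\end{enumerate}
\end{definition}

Every assignment to the free cells of a system extends to a unique solution. The value at $v$ depends on finitely many free cells $u\le v$, all with $\ell(u)\le\ell(v)$. Blocks are streams. By \ref{legal}(1) the levels in a small set are bounded, so small sets are countable.

When we take images and preimages of small sets, we discard illegal equations. Images of small sets are clearly small. By \ref{legal}(2), preimages of small sets are small, and images of streams and of protected sequences are streams and protected sequences. For the same reason, if $p$ is tame, then $f[p]$ has finitely many illegal members and finite intersection with every small set.

If $N$ is a model and $\eta\in N$, then a cell or a legal equation of rank $\eta$ belongs to $N$ exactly when its level is below $\delta_N$. If $o(\eta)=\omega_1$, then $w(e_{\delta_N})=\delta_N$.

\begin{lemma}\label{models}
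\begin{enumerate}
\item If $N$ is a model and $T$ is small of rank $\eta\in N$, then $T\cap N\subseteq T^*$ for some small $T^*\in N$.
\item Every uncountable $Y\subseteq V_\eta$ has an uncountable subset $Y'$ with the following property. Let $N$ be a model containing $\eta$ and $Y'$, let $\delta=\delta_N$, and let $C\subseteq Y'\cap N$ have finitely many members of level $\le\gamma$ for each $\gamma<\delta$. Then $C$ is a stream. If $o(\eta)=\omega_1$, then so is $e_\delta^{-1}[C]$.
\item If $T$ is small of rank $\eta$, then $\langle T\dn\xi:\xi<\eta\rangle$ is a light sequence of small sets.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Use induction on $\eta$. It suffices to treat $T=T(\emptyset,\{g\})$ with $g$ proper. Suppose first that $g=e\circ g'$ for a generator $e\in N$. A member of $T\cap N$ either is not $e$--legal or is the $e$--image of a member of $T(\emptyset,\{g'\})\cap N$, so the inductive hypothesis applies. Otherwise $o(\eta)=\omega_1$. Let $\delta=\delta_N$. By \ref{basic}(4) and \ref{legal}(2), $T\cap N\subseteq T(\emptyset,\{e_\delta\circ h:h\in H'\})$ for a finite set $H'$ of proper maps. Each $e_\delta\circ h$ falls under the first case.

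(2) Choose $f\in\cF_{\xi,\eta}$ with $Y\cap f[V_\xi]$ uncountable and $\xi$ least. Then $o(\xi)=\omega_1$, since other ranks have countably many generators. Let $Y'\subseteq Y\cap f[V_\xi]$ have order type $\omega_1$. Given $N$, we may assume that $f\in N$. Then $C$ is the image of a set $\bar C$ of cells of rank $\xi_\delta$ and level $<\delta$. By the minimality of $\xi$, only finitely many members of $\bar C$ lie in the range of any generator into $\xi_\delta$. Also, only finitely many lie below any given member.

Given $u\in\bar C$ and $H$, pick a generator $e$ into $\xi_\delta$ with $w(e)\ge\ell(u)$ through which the proper members of $H$ factor. Lemma \ref{path} gives paths to $u$ from almost all $v\in\bar C$. These are $H$--paths, since they avoid $\ran e$ until the end. So $\bar C$ is a stream, and both sets in the statement are images of $\bar C$.

(3) Use induction on $\eta$. At a successor rank, $T\dn\xi\subseteq\bigcup_e(e^{-1}[T])\dn\xi$, where $e$ ranges over the generators. Let $\eta$ be a limit and $T=T(F,H)$, with $H$ consisting of proper maps. Choose $\alpha$ so that $F\subseteq e_\alpha[V_{\eta_\alpha}]$ and the members of $H$ factor through $e_\alpha$. For $\xi\le\eta_\alpha$ we get from \ref{basic}(2), $(*)$ and $(\dagger)$ that
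\[T\dn\xi\subseteq\bigcup\{(e_\beta^{-1}[T])\dn\xi:\alpha^-\le\beta\le\alpha,\ \xi\le\eta_\beta\}.\]
For $\xi>\eta_\alpha$, every legal equation of rank $\xi$ with an image in $T$ lies in the small set $T^\xi=T(F\dn\xi,H\dn\xi)$. Finally, let $\eta_\alpha<\rho<\eta$ with $\rho$ a limit. By \ref{basic}(5), for all large $\xi<\rho$ every $f\in\cF_{\xi,\eta}$ has $|f\dn\rho|\le|f|$. For such $\xi$ we have $T\dn\xi\subseteq T^\rho\dn\xi$.
\end{proof}

We use the following finite form of the Halpern--L\"auchli theorem \cite{HL}.
\begin{enumerate}
\item[(HL)] Given $k<\omega$ and finitely many finitely branching trees $\mathcal T_j$ of height $\omega$ without maximal nodes, there is $M<\omega$ with this property. For every $k$--colouring of the product of the $M$th levels there are $n<M$, nodes $s_j\in\mathcal T_j$ of level $n$, and subsets $Y_j$ of the $M$th levels, such that each immediate successor of $s_j$ extends to a member of $Y_j$, and $\prod_jY_j$ is monochromatic.
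\end{enumerate}
Call $Z\subseteq V_\eta$ {\em rich\/} if for each $v\in Z$, every block of level $\le\ell(v)$ has infinitely many cells in $Z$.

\begin{lemma}\label{finite}
Let $Z$ be rich, let $\langle T_n:n<\omega\rangle$ be streamed, and let $k<\omega$. There are finite sets $I\subseteq\omega$ and $Z_0\subseteq Z$, with $Z\cap\con(T_n)\subseteq Z_0$ for $n\in I$, such that the following holds. For each $\psi:2^{Z_0}\to k$ there are $n\in I$ and a system $d$ on $Z_0$ such that $d\cap T_n=\emptyset$ and $\psi$ is constant on the solutions of $d$.
\end{lemma}

\begin{proof}
Put $F_n=Z\cap\con(T_n)$ and let $T_n\subseteq T(A_n,H_n)$. Split $\bigcup_nF_n$ into finitely many disjoint streams $C_j$. After passing to a subsequence we may assume the following for $n<n'$. The set $F_{n'}$ is disjoint from $A_n\supseteq F_n$. If $u\in F_n$ and $v\in F_{n'}$ lie in the same $C_j$, then $u<v$ and there is an $H_n$--path from $v$ to $u$.

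Let $\mathcal T_j$ be the tree whose $n$th level is $\prod_{m<n}2^{F_m\cap C_j}$, and take $M$ from (HL). Put $I=M$ and $F^*=\bigcup_{n<M}F_n$. For each pair $(v,u)$ as above with $n'<M$, fix a path. For each interior point of this path reserve a {\em relay}, that is, a set of $L$ cells of $Z$ in the corresponding block. Here $L$ is large, and the relays are disjoint from each other and from $\bigcup_{n<M}A_n$. Let $Z_0$ be the union of $F^*$ and the relays.

A {\em setting\/} of a relay assigns $0$ to an initial segment of it and $1$ to the rest. Given $\psi$, each choice of settings for all the relays induces a $k$--colouring of $2^{F^*}$. A sufficiently large finite grid, coloured with a fixed number of colours, contains a monochromatic $2\times\dots\times2$ subgrid. So, if $L$ is large enough, we can pick two settings for each relay so that all combinations induce the same colouring $\psi^*$.

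The two settings of a relay differ on an interval, whose first cell we call the {\em carrier}. Put into $d$ the equations copying the carrier to the rest of the interval, and constant equations for the other cells of the relay. Whatever values the carriers take, the colour is now given by $\psi^*$.

Apply (HL) to $\psi^*$. We get $n<M$ and a way to make $\psi^*$ constant while leaving $F_n$ free. The cells in $F_m$ for $m<n$ get constant values. Each $v\in F_m\cap C_j$ with $m>n$ becomes a function of the cells in $F_n\cap C_j$. Copy each such argument $u$ from carrier to carrier along the path chosen for $(v,u)$. Write the equation for $v$ in terms of the last copy, or of $u$ itself if the path has no interior point. Set unused carriers to $0$. All equations of $d$ are $H_n$--legal, the constant ones have heads outside $F_n$, and the others have heads outside $A_n$.
\end{proof}

In the next two propositions, $Z$ is rich, $U$ is an ultrafilter on $\omega_1$, and $c_i$ ($i<\omega_1$) are clopen subsets of $2^{V_\eta}$ that depend only on cells in $Z$. Two sets {\em agree on $d$} if they have the same intersection with $[d]$.

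\begin{proposition}\label{reduce}
There is $\gamma<\omega_1$ such that for each small $T$ the following holds for $U$--almost all $i$. On some finite system on $Z$ that is disjoint from $T$, the set $c_i$ agrees with a clopen set depending only on cells of level $\le\gamma$.
\end{proposition}

\begin{proof}
Fix a finite $F\subseteq Z$. Say that a small $T$ {\em works\/} if for $U$--almost all $i$, $c_i$ agrees with a set depending only on $F$ on some finite system on $Z\setminus F$ that is disjoint from $T$. We claim that there is $\gamma_F<\omega_1$ such that $T$ works whenever all cells in $\con(T)$ have level $>\gamma_F$.

Otherwise choose counterexamples $T_\alpha$ for $\alpha<\omega_1$. We may assume that the sets $\con(T_\alpha)$ are pairwise disjoint and of the same size. Apply \ref{models}(2) to their first elements, then to their second elements, and so on. This yields a streamed sequence $\langle T_n:n<\omega\rangle$ of counterexamples. Take $I,Z_0$ from \ref{finite} for $Z\setminus F$ and $k=2^{2^{|F|}}$. For each $i$, colour $\tau\in2^{Z_0}$ by the set of $\tau'\in2^F$ such that $\tau\cup\tau'$, extended by zeros, lies in $c_i$. We get $n_i\in I$ and a system on $Z_0$. Extend it by setting to $0$ the cells outside $F\cup Z_0$ on which $c_i$ depends. Since $n_i$ has a constant value $n$ on a set in $U$, the set $T_n$ works, a contradiction.

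Now choose a limit $\gamma$ such that $\gamma_F<\gamma$ for every finite $F\subseteq Z$ of levels $<\gamma$. Given $T$, let $F$ consist of the cells of $Z\cap\con(T)$ of level $<\gamma$. Apply the claim to the result of removing from $T$ its constant equations of level $<\gamma$.
\end{proof}

\begin{definition}\label{gentle}
A ccc forcing notion of size $\le\aleph_1$ is {\em gentle\/} if it comes with a name $K$ for a tame system and with conditions $\no(T)$, for small $T$, such that:
\begin{enumerate}
\item[(i)] $\no(\emptyset)$ is the weakest condition, $\no(T)$ increases with $T$, and $\no(T)$ forces $K\cap T=\emptyset$;
\item[(ii)] for each condition there is $\gamma<\omega_1$ such that it is compatible with $\no(T)$ whenever all members of $T$ have level $>\gamma$;
\item[(iii)] for each protected sequence $\langle T_n:n<\omega\rangle$ in the ground model, it is forced that $K\cap T_n=\emptyset$ for infinitely many $n$.
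\end{enumerate}
\end{definition}

\begin{proposition}\label{countable}
Assume {\rm CH} and let $Z$ be countable. Some gentle forcing notion adds a system $K$ on $Z$ and a clopen set $c$ such that the set of $i$ for which $c_i$ and $c$ agree on $K$ meets every member of $U$.
\end{proposition}

\begin{proof}
A {\em state\/} is a pair $(d,E)$, where $E\subseteq Z$ is finite and $d$ is a system on $E$. Its {\em free part\/} is the set of cells of $E$ that are not heads of $d$. A state $(d',E')$ {\em extends\/} it if $d\subseteq d'$, $E\subseteq E'$, and the heads of $d'\setminus d$ lie outside $E$.

A {\em challenge\/} consists of a small $T$ with $\con(T)=\emptyset$, a set $X\in U$, and a protected sequence $\langle T_n:n<\omega\rangle$. Let $c$ be a clopen set depending on cells in $Z$. A {\em $c$--answer\/} to the challenge at $(d,E)$ is an extension $(d',E')$ such that for some $n<\omega$ and $i\in X$:
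\begin{itemize}
\item $(d'\setminus d)\cap(T\cup T_n)=\emptyset$ and $Z\cap\con(T_n)\subseteq E'$;
\item $c_i$ and $c$ agree on $d'$.
\end{itemize}
By recursion on the ordinal $\alpha$, call a state {\em $(c,\alpha)$--good\/} if for each $\beta<\alpha$, every challenge has a $(c,\beta)$--good $c$--answer at it. An immediate induction, adding $d^*$ to every answer, shows:
\begin{enumerate}
\item[(S)] Let $(d,E)$ be $(c,\alpha)$--good, let $d\cup d^*$ be a system on $E$, and let $c,c'$ agree on $d\cup d^*$. Then $(d\cup d^*,E)$ is $(c',\alpha)$--good.
\end{enumerate}

\begin{claim}
Let $\alpha$ be an ordinal and let $(d,E)$ be a state with free part $F$.
\begin{enumerate}
\item[$(a)_\alpha$] The state is $(c,\alpha)$--good for some $c$ depending only on $F$.
\item[$(b)_\alpha$] Let $X\in U$ and $\con(T)=\emptyset$. For some $c$ depending only on $F$ there is a $(c,\alpha)$--good extension $(d',E')$ with free part $F$ such that $(d'\setminus d)\cap T=\emptyset$, and $c$ agrees on $d'$ with $c_i$ for some $i\in X$.
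\end{enumerate}
\end{claim}

\begin{proof}[Proof of the Claim]
Clause $(a)_0$ is trivial. For $(b)_0$, pick $i\in X$ and set to $0$ the cells outside $E$ on which $c_i$ depends. At limits $(a)_\alpha$ follows from the earlier instances, since there are finitely many candidates for $c$.

Assume $(a)_\alpha$, where $\alpha>0$. Starting from $s_0=(d,E)$, build states $s_m$ with free part $F$. Choose $c^m$ depending only on $F$ so that $s_m$ is $(c^m,\alpha)$--good. Take a $c^m$--answer to the challenge given by $T$, $X$ and $T_n=\emptyset$. Set its new free cells to $0$ to get $s_{m+1}$. There are $m<m'$ with $c^m=c^{m'}$, and then $s_{m'}$ witnesses $(b)_\alpha$.

Assume $(b)_\alpha$ and suppose that $(a)_{\alpha+1}$ fails at $(d,E)$. For each of the finitely many $c$ depending on $F$, some challenge has no $(c,\alpha)$--good $c$--answer. Taking unions of the small sets and the intersection of the sets $X$, we get one challenge that defeats all $c$. Apply \ref{finite} to $Z\setminus E$, $\langle T\cup T_n:n<\omega\rangle$ and $k=2^{2^{|F|}}$ to get $I$ and $Z_0$. Apply $(b)_\alpha$ to the state $(d,E\cup Z_0)$, the set $X$, and the non-constant members of $T\cup\bigcup_{n\in I}T_n$. This gives $(d',E')$ and a set $c^*$ depending only on $F\cup Z_0$. Colour each $\tau\in2^{Z_0}$ by the section of $c^*$ at $\tau$. We get $n\in I$ and a system $d^*$ on $Z_0$, disjoint from $T\cup T_n$, on which $c^*$ agrees with some $c$ depending only on $F$. By (S), $(d'\cup d^*,E')$ is a $(c,\alpha)$--good $c$--answer, a contradiction.
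\end{proof}

Call a state {\em $c$--good\/} if it is $(c,\alpha)$--good for all $\alpha$. Every state is $c$--good for some $c$, and at a $c$--good state every challenge has a $c$--good $c$--answer.

Our conditions are the symbols $\no(T)$, ordered by inclusion of the sets $T$, and the tuples $(c,d,E,T)$ such that $(d,E)$ is $c$--good, $T$ is small and $Z\cap\con(T)\subseteq E$. A tuple $(c,d',E',T')$ is stronger than $(c,d,E,T)$ if $(d',E')$ extends $(d,E)$, $T\subseteq T'$ and $(d'\setminus d)\cap T=\emptyset$. It is stronger than $\no(T)$ if $T\subseteq T'$ and $d'\cap T=\emptyset$. Let $K$ be the union of the generic $d$'s.

The tuples are dense, because the state $(\emptyset,Z\cap\con(T))$ is $c$--good for some $c$. Tuples with the same $c,d,E$ are compatible, so the forcing is ccc. Any small set without constant equations can be added to $T$, so $K$ is tame. Clauses (i) and (ii) of \ref{gentle} are clear. Given a tuple, $X\in U$ and a protected sequence, discard the finitely many $T_n$ that meet $d$, and any initial segment of the sequence. Answer the challenge formed by the non-constant members of $T$, by $X$ and by the remaining sequence, and add the relevant $T_n$ to $T$. By density this gives (iii) and the assertion about $U$.
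\end{proof}

\section{Iterating along a scaffold}

In this section we assume CH and fix a scaffold. A forcing $\bbP_\eta$ has generic filter $G_\eta$, and the next step $\bbQ_\eta$ adds a system $p_\eta$ of rank $\eta$. Part of it is inherited. In $\bV[G_\eta]$ put
\[b_\eta^\zeta=\{f(\vare):\xi\le\zeta,\ \vare\in p_\xi,\ f\in\cF_{\xi,\eta},\ |f|<\ell(\vare)\},\qquad b_\eta=\bigcup_{\zeta<\eta}b^\zeta_\eta.\]
For a generator $e$ from $\zeta$ into $\eta$ write $u_e=e[p_\zeta]$, and write $u_\alpha$ for $u_{e_\alpha}$. Thus the members of $u_e\setminus b_\eta$ have level $\le w(e)$.

\begin{definition}
\begin{enumerate}
\item The {\em standard step\/} at $\eta$ consists of the pairs $(p,T)$ such that $T$ is small, $p\supseteq b_\eta$ is a system, and $p=^*b_\eta\cup\bigcup_{e\in J}u_e$ for a finite set $J$ of generators into $\eta$. We let $(p,T)\le(p',T')$ if $p\subseteq p'$, $T\subseteq T'$ and $(p'\setminus p)\cap T=\emptyset$. We put $\no(T)=(b_\eta,T)$, and $p_\eta$ is the union of the generic $p$'s.
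\item In an {\em iteration along the scaffold}, each $\bbQ_\eta$ is the standard step, except that at an idle rank it may be a gentle forcing whose system $K$ has heads free in $b_\eta$. In that case $p_\eta=b_\eta\cup K$.
\item $\bbP_\eta$ consists of the functions $q$ on $\eta$ such that each $q(\xi)$ is a $\bbP_\xi$--name for a member of $\bbQ_\xi$, and for some light sequence $\langle T_\xi:\xi<\eta\rangle\in\bV$ we have $q(\xi)=\no(T_\xi)$ for all but finitely many $\xi$. We call such coordinates {\em negative}. The order is the usual one for iterations.
\end{enumerate}
\end{definition}

Light sequences are closed under restrictions, splicing and finite unions. So $\bbP_\zeta$ is a complete subforcing of $\bbP_\eta$ for $\zeta<\eta$, and $\bbP_{\eta+1}=\bbP_\eta*\bbQ_\eta$. The standard step satisfies \ref{gentle}(i),(ii) with $K=p_\eta\setminus b_\eta$. Since $w(e_\alpha)\ge\alpha$, we have:
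\begin{enumerate}
\item[$(\ddagger)$] if $\eta$ is a limit, $\gamma<o(\eta)$ and $\eta_\gamma<\xi<\eta$, then $T\dn\xi$ has no member of level $\le\gamma$.
\end{enumerate}
In particular, if $o(\eta)=\omega_1$, then $\bbP_\eta$ is the direct limit of the earlier forcings.

\begin{theorem}\label{iteration}
In an iteration along a scaffold the following hold for every rank $\eta$.
\begin{enumerate}
\item[(A)] $\bbP_\eta$ and $\bbP_{\eta+1}$ are ccc.
\item[(B)] $b_\eta$ and $p_\eta$ are tame systems, and $f[p_\xi]\subseteq^*p_\eta$ for all $f\in\cF_{\xi,\eta}$.
\item[(C)] Let $f\in\cF_{\xi,\eta}$, and let $\langle T_n:n<\omega\rangle\in\bV[G_{\xi+1}]$ be a protected sequence of rank $\xi$ whose terms are disjoint from $p_\xi$. Then $f[T_n]\cap p_\eta=\emptyset$ for infinitely many $n$.
\item[(D)] Every block has infinitely many cells that are free in $p_\eta$.
\end{enumerate}
\end{theorem}

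\begin{proof}
We use induction on $\eta$.

\begin{claim}
$\bbP_\eta$ is ccc.
\end{claim}

\begin{proof}[Proof of the Claim]
We may assume that $\eta$ is a limit. If $o(\eta)<\omega_1$, then among $\aleph_1$ conditions uncountably many are negative from the same $\zeta$ on. Two of these are compatible below $\zeta$, and hence compatible.

Let $o(\eta)=\omega_1$ and let $q_\delta\in\bbP_\eta$ for $\delta<\omega_1$. Suppose that $\delta=\delta_N$ for a model $N\ni\eta$. For large $\xi<\eta_\delta$ we have $q_\delta(\xi)=\no(T_\xi)$ with $T_\xi\subseteq T\dn\xi$, where $T$ is small of rank $\eta_\delta$. By \ref{models}(1), applied to $e_\delta[T]$, the levels below $\delta$ that occur in $T$ are bounded below $\delta$. So by $(\ddagger)$ there is $\alpha<\delta$ such that for $\eta_\alpha\le\xi<\eta_\delta$ the coordinate $q_\delta(\xi)$ is negative and all members of $T_\xi$ have level $\ge\delta$.

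Fix $\alpha$ on a stationary set of $\delta$. Thin this set out to an uncountable one in which the following holds for $\delta<\delta'$. The condition $q_\delta$ is trivial from $\eta_{\delta'}$ on, and the bounds \ref{gentle}(ii) for its finitely many non-negative coordinates are forced to be below $\delta'$. If $q_\delta$ and $q_{\delta'}$ are compatible below $\eta_\alpha$, then they can be combined coordinate by coordinate above it. Such a pair exists by the inductive hypothesis.
\end{proof}

\begin{claim}\label{MN}
Let $e$ be a generator from $\zeta$ into $\eta$.
\begin{enumerate}
\item All but finitely many members of $b^\zeta_\eta$ with head in $e[V_\zeta]$ belong to $u_e$. The same holds for $u_{e'}$ in place of $b^\zeta_\eta$, if $e'$ is a generator from a rank $\le\zeta$.
\item Let $T\in\bV$ be small of rank $\eta$, and let $q\in\bbP_\eta$ be negative above $\zeta$. Then $q$ can be strengthened above $\zeta$ to force $b_\eta\cap T\subseteq b^\zeta_\eta$.
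\end{enumerate}
\end{claim}

\begin{proof}[Proof of the Claim]
(1) Let $f(\vare)$ be such a member. By $(*)$ it equals $e((f\dn\zeta)(\vare))$. Write $f\dn\zeta=g\circ f'$ as in \ref{basic}(5), with $g$ from some rank $\xi$. Then $f'(\vare)\in p_\xi$, and $g[p_\xi]\subseteq^*p_\zeta$ for each of the finitely many $g$. For $u_{e'}$ use $g=e'\dn\zeta$.

(2) Add $T\dn\xi$ to the coordinate $q(\xi)$ for $\zeta<\xi<\eta$, as \ref{models}(3) allows. Write a member of $b_\eta\cap T$ as $f(\vare)$ with $\vare\in p_\xi$, $|f|<\ell(\vare)$ and $\xi$ least. Then $\vare\in(p_\xi\setminus b_\xi)\cap T\dn\xi$, so $\xi\le\zeta$.
\end{proof}

We prove (B). The members of $b_\eta$ are legal by \ref{legal}(1). Suppose that two of them, $f(\vare)$ and $f'(\vare')$, come from ranks $\xi\le\xi'$ and have the same head. By \ref{basic}(2), $(f\dn\xi')(\vare)\in p_{\xi'}$. So this equation is $\vare'$, and $f(\vare)=f'(\vare')$ by $(*)$. Thus $b_\eta$ is a system. At a successor rank it is tame, being covered by the sets $u_e$. At a limit rank, the heads of a small set $T$ lie in the range of $e_\alpha$ for all large $\alpha$. So by \ref{MN} densely many conditions force $b_\eta\cap T\subseteq^*u_\alpha\cap T$ for some $\alpha$, and the latter set is finite.

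At an idle rank $b_\eta$ is the previous system, so (B) holds for a gentle step. Consider the standard step and a generator $e$ from $\zeta$. If different members of $u_e$ and $b_\eta$ have the same head, then their level is $\le w(e)$, and so the second one lies in $b_\eta^\zeta$. Together with \ref{MN}(1), this shows that any condition can be extended to include all but finitely many members of $u_e$. The systems in conditions are tame, and $T$ can always be enlarged. Now (B) follows by density.

We prove (C) for $\xi<\eta$. For a gentle step it follows from the inductive hypothesis and \ref{gentle}(iii). For the standard step let $q\in\bbP_{\eta+1}$ with $q(\eta)=(p,T)$. We may assume that $q\rest\eta$ forces $p\subseteq b_\eta\cup d\cup\bigcup_{e'\in J}u_{e'}$ for fixed finite $d$ and $J$. Choose a generator $e$, from a rank $\zeta\ge\xi$, such that $f$ factors through $e$, the members of $J$ come from ranks $\le\zeta$, and $q\rest\eta$ is negative above $\zeta$. In $\bV[G_{\zeta+1}]$ infinitely many $f[T_n]$ are disjoint from $u_e$. By \ref{MN}(1), almost all of these are disjoint from $b^\zeta_\eta\cup d\cup\bigcup_{e'\in J}u_{e'}$. Strengthen $q\rest(\zeta+1)$ to decide such an $n$, as large as we wish, and a small set $T^+\in\bV$ including $f[T_n]$. Apply \ref{MN}(2) to $T^+$, and add $T^+$ to $T$. The result forces $f[T_n]\cap p_\eta=\emptyset$.

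Clause (D) holds for $\eta=0$ by density. In general, any block is $f[V_0]$ for some map $f$. Apply (C) to the sets $T(\{v\},\emptyset)$, where $v$ runs through the free cells of $p_0$, and recall that only finitely many members of $p_\eta$ fail to be $f$--legal.

It remains to show that the standard step is ccc in $\bV[G_\eta]$. Suppose first that there are countably many generators into $\eta$. Let $N$ be a model of $\bV[G_\eta]$ containing $\eta$, the earlier systems and a maximal antichain $\mathcal A$. Given $(p,T)$, the system $p^0=b_\eta\cup(p\cap N)$ belongs to $N$. Take a small $T^*\in N$ including $T\cap N$. In $N$, extend $(p^0,T^*)$ to some $(p',T')$ above a member of $\mathcal A$. Both $p'\setminus b_\eta$ and $T'$ are subsets of $N$, so $(p\cup p',T\cup T')$ extends $(p,T)$ and $(p',T')$. Thus $\mathcal A\subseteq N$.

\begin{claim}
If $o(\eta)=\omega_1$, then the standard step is ccc.
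\end{claim}

\begin{proof}[Proof of the Claim]
Let $(p^i,T^i)$ be conditions for $i<\omega_1$. After strengthening and thinning out, $p^i=^*b_\eta\cup u_{\alpha_i}$ with $\alpha_i\ge i$, and $T^i=T(F^i,H^i)$. We may assume that the $F^i$ have the same size and form a $\Delta$--system with root $R$. We may also assume that for each $j$ the $j$th elements of the sets $F^i\setminus R$ form a set $Y'$ as in \ref{models}(2).

Take a model $N\in\bV$ containing $\bbP_\eta$ and names for all this. Put $\delta=\delta_N$, $\zeta=\eta_\delta$ and $p=p^\delta$. We shall find $i<\delta$ with
\begin{equation}\label{goal}
p^i\subseteq p\quad\text{and}\quad p\cap T^i\subseteq p^i.
\end{equation}
Then $(p,T^\delta\cup T^i)$ extends the conditions with indices $i$ and $\delta$.

Call a cell or legal equation {\em low\/} if its level is $<\delta$. We identify the low objects of ranks $\zeta$ and $\eta$ through $e_\delta$. By \ref{basic}(4), $b_\zeta$ and $b_\eta$ have the same low part. The low part of $p$ is $=^*$ to that of $u_{\alpha_\delta}$, so it almost includes that of $p_\zeta$. For $i<\delta$ the sets $p^i\setminus b_\eta$ and $T^i$ are low. The sequence of these sets belongs to $\bV[G_\zeta]$, because $\bbP_\eta$ is ccc and $N\cap\bbP_\eta\subseteq\bbP_\zeta$.

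Fix $\delta_n\nearrow\delta$ and increasing finite sets $L_n$ exhausting the low equations. In $\bV[G_\zeta]$ we describe a way to extend any $(s,T)\in\bbQ_\zeta$, called an {\em $n$--round}.

First enlarge $T$ so that its low part is a small set belonging to $N$, using \ref{models}(1). Let $E$ be a finite set of low cells containing $R$, the heads of $L_n$, and the low cells in $\con(T)$. For a set $t$ of equations, let $t\rest E$ consist of its members with head in $E$, and let $t^\circ$ consist of its other low members. Go through the finitely many systems $\tau$ with heads in $E$ whose members are constant or belong to $L_n\cup s$. For each $\tau$, with $(s,T)$ the current condition, look for $i\in[\delta_n,\delta)$ such that
\begin{equation}\label{search}
p^i\rest E=\tau,\qquad s^\circ\subseteq p^i,\qquad p^i\cap T^\circ\subseteq s.
\end{equation}
If there is one, choose it and pass to the stronger condition $(s\cup(p^i)^\circ,T\cup T^i)$. At the end add $T(E,\emptyset)$ to $T$.

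By genericity, for each $n$ the outcome $(s_n,S_n)$ of some $n$--round lies in the generic filter of $\bbQ_\zeta$. Let $E_n$ be its set $E$. Let $T_n$ consist of the low members of $S_n\setminus(s_n\cup L_n)$ other than the constant equations with head in $E_n$. Then $T_n\cap p_\zeta=\emptyset$, and no equation is in infinitely many $T_n$. The set $\con(T_n)$ is covered by the sets $F^i\setminus R$ for the finitely many $i\ge\delta_n$ chosen in the round. So $\langle T_n:n<\omega\rangle\in\bV[G_{\zeta+1}]$ is protected, by \ref{models}(2).

By (C) at the rank $\eta_{\alpha_\delta}$, infinitely many $T_n$ are disjoint from $p$. Fix such an $n$, so large that $p_\zeta^\circ\subseteq p$ for $E=E_n$. Then $p\rest E$ is one of the systems $\tau$ of the round, $s_n^\circ\subseteq p$, and $p\cap S_n^\circ\subseteq s_n$. Every intermediate condition $(s,T)$ of the round has $s_n\cap T\subseteq s$. Hence it satisfies
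\begin{equation}\label{between}
s^\circ\subseteq p\quad\text{and}\quad p\cap T^\circ\subseteq s.
\end{equation}
So when $\tau=p\rest E$ was treated, \eqref{search} held for $i=\delta$. Since every $p^i$ includes $b_\eta$, statement \eqref{search} involves only $b_\eta$, $E$, $\tau$ and the low parts of $s\setminus b_\zeta$ and $T$. All of these are in $N[G_\eta]$. By elementarity some $i\in[\delta_n,\delta)$ was chosen at this point. The next condition of the round has $s^\circ=(p^i)^\circ$ and $T\supseteq T^i$. Now \eqref{between} and $p^i\rest E=p\rest E$ give \eqref{goal}.
\end{proof}

This completes the induction.
\end{proof}

Conditions in $\bbP_\eta$ have countable support. So, using nice names, each $\bbP_\eta$ has size $\le\aleph_1$ and preserves CH, and an iteration along a scaffold is coded by a member of $\mathcal H(\aleph_2)$.

\section{Forcing the ultrafilter}

Assume GCH. We force in three stages. The first adds a scaffold with an iteration along it, the second is that iteration, and the third adds $\aleph_3$ reals.

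\begin{definition}
A condition $\bc\in\bbS$ consists of
\begin{itemize}
\item a scaffold of some height $\eta$ and an iteration along it;
\item $\bbP_{\xi+1}$--names $B_\xi$ ($\xi\le\eta$) for subsets of $\omega_1$, all finite intersections of which are forced to be uncountable;
\item an increasing map $h:\theta_\eta\to\omega_3$.
\end{itemize}
The pair $(\eta,h)$ is the {\em top\/} of $\bc$. A condition with top $(\eta',h')$ is stronger than $\bc$ if it end-extends the first two items and $h=h'\circ f$ for some $f\in\cF_{\eta,\eta'}$.
\end{definition}

Unless we say otherwise, a new rank gets the standard step and $B_\eta=\omega_1$.

A {\em chain\/} is an increasing sequence of conditions $\bc_\alpha$, with tops $(\eta_\alpha,h_\alpha)$ and $\eta_\alpha$ strictly increasing, together with a strictly increasing continuous sequence of countable weights $\gamma_\alpha$. We require that $\gamma_0=0$, that $\gamma_{\alpha+1}\ge|h_{\alpha+1}^{-1}\circ h_\alpha|$, and that at each limit index we take the following {\em limit\/} of the earlier terms. Its height is $\eta=\sup_\alpha\eta_\alpha$, and $h$ enumerates $\bigcup_\alpha\ran h_\alpha$. The thread consists of the maps $e_\alpha=h^{-1}\circ h_\alpha$ with weights $\gamma_\alpha$, and the proper maps into $\eta$ are the maps $e_\alpha\circ f$.

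The demands of \ref{scaffold} are immediate, so by \ref{iteration} the limit of a chain of length $\le\omega_1$ is a condition. Hence $\bbS$ adds no $\omega_1$--sequences of ordinals, and the heights in the generic filter are cofinal in $\omega_2$.

Among $\aleph_3$ conditions there are two that differ only in their maps $h,h'$, where for some $\sigma$ we have $h\rest\sigma=h'\rest\sigma$ and the rest of $\ran h'$ lies above $\ran h$. A successor rank as in \ref{scaffold}(b) amalgamates them. So $\bbS$ is $\aleph_3$--cc. The same operation with $\sigma=0$ shows that the union $\Lambda$ of the generic ranges is unbounded in $\omega_3$.

Let $\bG\subseteq\bbS$ be generic. The direct limit $\bbP$ of the $\bbP_\eta$, $\eta<\omega_2$, is ccc and has size $\aleph_2$. Let $G\subseteq\bbP$ be generic and put $\bW=\bV[\bG][G]$. In $\bW$ we have $2^{\aleph_1}=\aleph_2$ and $\aleph_3^{\aleph_1}=\aleph_3$.

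Let $p$ be a set of equations with distinct heads and let $\tau$ be a finite partial function from cells to $2$. We get $p[\tau]$ from $p$ by deleting the equations with head in the domain of $\tau$ and adding the equations $x(v)=\tau(v)$.

\begin{definition}
In $\bW$, the forcing $\bbR$ consists of the sets
\[r(\eta,h,\tau)=\{x\in2^{\Lambda\times\omega}:x\circ h\in[p_\eta[\tau]]\},\]
where $(\eta,h)$ is the top of a member of $\bG$. Smaller sets are stronger. The generic filter determines a point $x^*$ lying in all its members.
\end{definition}

\begin{observation}\label{absorb}
Let $p$ be a set of equations with distinct heads, and let $t\subseteq^*p$. Let $E$ be a finite set of cells that contains the heads and arguments of $t\setminus p$, and the arguments of those members of $p$ whose head is in $E$. If $y$ satisfies the members of $t$ with head in $E$, then $[p[y\rest E]]\subseteq[t]$.
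\end{observation}

Such a set $E$ exists by K\"onig's lemma. By \ref{iteration}(B), a non-empty intersection of finitely many members of $\bbR$ and a clopen set therefore includes a member of $\bbR$, with any sufficiently late top. In particular, two conditions are compatible if and only if they intersect.

\begin{lemma}\label{cover}
In $\bW$, let $\mathcal D_j$ ($j<\omega_1$) be dense open subsets of $\bbR$. There is a top $(\eta,h)$ such that for all $j$ and $\tau$, the set $r(\eta,h,\tau)$ splits into finitely many relatively clopen pieces, each included in a member of $\mathcal D_j$.
\end{lemma}

\begin{proof}
We argue by density in $\bbS$, building a chain of length $\omega_1$ above a given condition. Let $\alpha$ be a limit. Choose $\bc_{\alpha+1}$ so that for each $j<\alpha$, and each $\tau$ on cells of rank $\eta_\alpha$ and level $\le\gamma_\alpha$, there is a $\bbP_{\eta_{\alpha+1}+1}$--name $\tau'$ for which $\bc_{\alpha+1}$ forces that
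\[r(\eta_{\alpha+1},h_{\alpha+1},\tau')\text{ belongs to }\mathcal D_j\text{ and is included in }r(\eta_\alpha,h_\alpha,\tau).\]
This is possible because there are countably many tasks, $\bbP$ is ccc, $\bbS$ adds no countable sequences, and \ref{absorb} moves a condition to any later top. Choose $\gamma_{\alpha+1}$ above the levels of all cells that can occur in these $\tau'$. Let $(\eta,h)$ be the top of the limit of the chain, and add one idle rank $\eta+1$. We show that $(\eta+1,h)$ is forced to be as required.

Let $\mathcal E_j\in\bV[G_\eta]$ be the family of the sets of equations $e_{\alpha+1}[p_{\eta_{\alpha+1}}[\tau']]$ arising from the tasks for $j$.

\begin{claim}
For every $j$ and every $\tau_0$ of rank $\eta$ there is $t\in\mathcal E_j$ such that $[t]$ meets $[p_\eta[\tau_0]]$.
\end{claim}

\begin{proof}[Proof of the Claim]
Let $(p,T)\in\bbQ_\eta$. Choose a limit $\alpha>j$ so large that $p\subseteq^*b_\eta\cup u_\alpha$, and the cells of $\tau_0$ and the members of $p\setminus b_\eta$ have level $\le\gamma_\alpha$. Let $p^-$ be the set of members of $p[\tau_0]$ of level $\le\gamma_{\alpha+1}$. By $(\dagger)$, the members of $b_\eta$ of level $\le\gamma_{\alpha+1}$ belong to $u_\alpha$. So $p^-\setminus u_\alpha$ is finite and has levels $\le\gamma_\alpha$. By \ref{absorb} there is $\tau$, on cells of level $\le\gamma_\alpha$, with $[u_\alpha[\tau]]\subseteq[p^-]$. The corresponding task gives $t\in\mathcal E_j$ with $t=^*u_{\alpha+1}$ and $[t]\subseteq[p^-]$. Pick $y\in[t]$.

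Extend $(p,T)$ to $(p',T)$ with $t\subseteq^*p'$, adding only members of $t$. Take $E$ as in \ref{absorb} for $t$ and $p'$, containing the cells of $\tau_0$. By the choice of $\gamma_{\alpha+1}$, we can take $E$ to consist of cells of level $\le\gamma_{\alpha+1}$. So $y$ satisfies the members of $p'[\tau_0]$ with head in $E$. The condition $(p',T\cup T(E,\emptyset))$ forces that $p_\eta$ has no further equations with head in $E$. By \ref{absorb}, it forces $[p_\eta[y\rest E]]\subseteq[t]\cap[p_\eta[\tau_0]]$.
\end{proof}

Each $t\in\mathcal E_j$ is almost included in $p_\eta$. So the sets $[t]\cap[p_\eta[\tau_0]]$ are relatively clopen in $[p_\eta[\tau_0]]$, and by the Claim their union is dense in it.

Fix $j$, $\tau_0$ and $(p,T)\in\bbQ_{\eta+1}$. Let $F$ be the finite set of free cells of $p_\eta[\tau_0]$ that are heads of $p$ or belong to $\con(T)$. Treating the members of $2^F$ in turn, find a finite assignment $\tau_1$ to other free cells such that for each $\tau_2\in2^F$, the set $[p_\eta[\tau_0\cup\tau_1\cup\tau_2]]$ is included in some $[t]$ with $t\in\mathcal E_j$. Add the constant equations of $\tau_1$ to $p$. This forces that the values on $F$ split $r(\eta+1,h,\tau_0)$ as required.
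\end{proof}

\begin{corollary}\label{reading}
\begin{enumerate}
\item $\bbR$ is $\aleph_2$--cc.
\item For every $\varphi:\omega_1\to{\rm Ord}$ in $\bW^\bbR$ there is in $\bW$ a sequence of finite sets $S_i$ with $\varphi(i)\in S_i$ for all $i<\omega_1$.
\item If $A$ names a subset of $\omega_1$, then for densely many $r$ there is in $\bW$ a sequence of clopen sets $c_i$ such that $r$ forces $A=\{i:x^*\in c_i\}$.
\item $\bbR$ preserves cardinals and forces $2^{\aleph_0}=2^{\aleph_1}=\aleph_3$.
\end{enumerate}
\end{corollary}

\begin{proof}
For a fixed top the conditions $r(\eta,h,\tau)$ form a predense set of size $\le\aleph_1$, since by \ref{iteration}(B) every condition with a later top is covered by finitely many of them. Now (1)--(3) follow from \ref{cover}. Clauses (1) and (2) show that cardinals are preserved, and counting names gives $2^{\aleph_1}\le\aleph_3$. If $\mu<\nu$ are in $\Lambda$, then by \ref{iteration}(D) densely many conditions have a free cell $(\nu,k)$, which we can use to force $x^*(\nu,k)\ne x^*(\mu,k)$. So $2^{\aleph_0}\ge|\Lambda|=\aleph_3$.
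\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Force with $\bbS*\bbP*\bbR$. Let $U^*$ be the filter generated by the sets $B_\eta$, $\eta<\omega_2$. All its members are uncountable.

\begin{claim}
$U^*$ is an ultrafilter.
\end{claim}

\begin{proof}[Proof of the Claim]
Let $A$ name a subset of $\omega_1$. By \ref{reading}(3) and \ref{absorb}, any condition of the three-step forcing has an extension $(\bc,q,r(\eta,h,\tau))$ of the following kind. The top of $\bc$ is $(\eta,h)$, $q\in\bbP_{\eta+1}$, and there is a $\bbP_{\eta+1}$--name for a sequence of clopen sets $c_i\subseteq2^{V_\eta}$ such that $A=\{i:x^*\circ h\in c_i\}$ is forced. We add two idle ranks to $\bc$.

Work in $\bV[G_{\eta+1}]$. The set $Z$ of free cells of $p_\eta[\tau]$ is rich, and we may assume that each $c_i$ depends only on cells in $Z$. Let $U$ be a uniform ultrafilter containing the $B_\xi$, $\xi\le\eta$, and take $\gamma$ from \ref{reduce}. At rank $\eta+1$ use the standard step. Let $B_{\eta+1}$ be the set of $i$ such that $c_i$ agrees on $p_{\eta+1}[\tau]$ with a clopen set $c_i'$ depending only on cells of level $\le\gamma$.

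This set meets every $X\in U$. Indeed, given a condition $(p,T)$, apply \ref{reduce} to $T\cup T(F,\emptyset)$, where $F$ is the finite set of heads of $p\setminus p_\eta$. We get $i\in X$ and a finite system which can be added to $p$, and which then forces $i\in B_{\eta+1}$. So finite intersections of the $B_\xi$ remain uncountable.

Now work in $\bV[G_{\eta+2}]$. The set $Z'$ of free cells of $p_{\eta+1}[\tau]$ of level $\le\gamma$ is countable and rich. We may assume that each $c_i'$ depends only on cells in $Z'$, and we put $c_i'=\emptyset$ for $i\notin B_{\eta+1}$. Let $U'$ be a uniform ultrafilter containing the $B_\xi$, $\xi\le\eta+1$. At rank $\eta+2$ use the gentle forcing that \ref{countable} gives for $Z'$, $U'$ and the $c_i'$. Let $B_{\eta+2}$ be the set of $i\in B_{\eta+1}$ such that $c_i'$ and $c$ agree on $K$. It meets every member of $U'$, so we have defined a condition of $\bbS$.

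The set $r(\eta+2,h,\tau)$ is included in $r(\eta,h,\tau)$. It forces that for all $i\in B_{\eta+2}$, we have $i\in A$ if and only if $x^*\circ h\in c$. So it forces that $B_{\eta+2}$ is included in $A$ or disjoint from $A$.
\end{proof}

Thus $U^*$ is a uniform ultrafilter on $\omega_1$ with $\chi(U^*)\le\aleph_2<2^{\aleph_1}$, which answers Kunen's question. It remains to get a reasonable one.

First, $U^*$ is weakly reasonable. By \ref{reading}(2) it suffices to consider functions $f\in\bW$. By density we may assume that $f$ has a $\bbP_{\eta+1}$--name, where $\eta$ is the height of a given $\bc$. List the finite intersections of the $B_\xi$, $\xi\le\eta$, as $\langle X_\beta:\beta<\omega_1\rangle$. Choose an increasing continuous sequence $\langle\delta_\alpha:\alpha<\omega_1\rangle$ such that $[\delta_\alpha+f(\delta_\alpha),\delta_{\alpha+1})$ meets $X_\beta$ for all $\beta\le\alpha$. Add an idle rank, and let $B_{\eta+1}$ be the union of these intervals.

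In the final model $U^*$ is countably incomplete. So it projects to a non-principal ultrafilter $d$ on $\omega$, with a base $\{a_\xi:\xi<\omega_2\}$. Put
\[D=\big\{A\subseteq\omega_1:\{\alpha:\{n:\omega\cdot\alpha+n\in A\}\in d\}\in U^*\big\}.\]
Each $B\in U^*$ defines a filter from the copies of $d$ on the intervals $[\omega\cdot\alpha,\omega\cdot\alpha+\omega)$, $\alpha\in B$, and $D$ is the directed union of these filters. It inherits weak reasonableness from $U^*$, since $\omega\cdot\delta=\delta$ on a club. So $D$ is reasonable. By \ref{reading}(2), it has a base consisting of the sets
\[\Big\{\omega\cdot\alpha+n:\alpha\in B,\ n\in\bigcap_{\xi\in S_\alpha}a_\xi\Big\},\]
where $B$ is in a fixed base of $U^*$ of size $\le\aleph_2$, and $\langle S_\alpha:\alpha<\omega_1\rangle\in\bW$ is a sequence of finite subsets of $\omega_2$. There are $\aleph_2$ such sequences. Finally, no uniform ultrafilter on $\omega_1$ has a base of size $\aleph_1$, so $\chi(D)=\aleph_2$.
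\end{proof}

\section{Cardinals with $\lambda=\lambda^{<\lambda}$}

The programme of \cite{Sh830} was aimed particularly at inaccessible cardinals. There its first goal cannot be reached. Recall that an ultrafilter $D$ on $\lambda$ is {\em regular\/} if there are finite sets $W_i\subseteq\lambda$ such that $\{i:\alpha\in W_i\}\in D$ for all $\alpha<\lambda$. Shelah proved in \cite{Sh830} that weakly reasonable ultrafilters are regular.

\begin{proposition}
If $\lambda=\lambda^{<\lambda}>\omega$, then every regular ultrafilter $D$ on $\lambda$, and so every weakly reasonable one, has $\chi(D)=2^\lambda$.
\end{proposition}

\begin{proof}
We may take the $W_i$ to be non-empty finite subsets of the tree $2^{<\lambda}$. Split the limit ordinals below $\lambda$ into stationary sets $S_0,S_1$. For $y\in2^\lambda$ consider the members of $W_i$ that have the longest common initial segment with $y$, and let $l_i(y)$ be the least of their lengths. Put $c_y(i)=1$ if $l_i(y)\in S_1$, and $c_y(i)=0$ otherwise. Each $c_y$ is constant on a member of any base of $D$. So it suffices to show that for $B\in D$ and $k<2$, the set $Y=\{y:c_y\rest B\equiv k\}$ has size $\le\lambda$.

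Let $y\in Y$ and $\gamma\in S_{1-k}$. Pick $i\in B$ with $y\rest\gamma\in W_i$. Pick $\alpha<\gamma$ such that every member of $W_i$ extending $y\rest\alpha$ also extends $y\rest\gamma$. If $y'$ extends $y\rest\alpha$ but not $y\rest\gamma$, then $l_i(y')=\gamma$, so $y'\notin Y$. By Fodor's lemma one $\alpha$ serves for unboundedly many $\gamma$. Then $y$ is the only member of $Y$ extending $y\rest\alpha$. Hence $|Y|\le2^{<\lambda}=\lambda$.
\end{proof}

A reasonable ultrafilter is {\em very reasonable\/} \cite{Sh830} if its family of filters can be chosen $({<}\lambda^+)$--directed. We have not shown this for the ultrafilter of Theorem \ref{main}.

\begin{problem}
Is it consistent that some very reasonable ultrafilter $D$ on $\omega_1$ has $\chi(D)<2^{\aleph_1}$?
\end{problem}

\end{document}
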